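\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}

\title{Total degree interpolation on the cube with a polylogarithmic\\ Lebesgue constant in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recovery of a function on $[-1,1]^d$ by a polynomial of total degree $q$ from values at deterministic points. Discrete least squares methods achieve stability by using more points than the dimension $N=\binom{q+d}{d}$ of the polynomial space. We show that, up to logarithmic factors, no extra point is needed. For every $d$ and every $q\ge2$ there are exactly $N$ points whose Lebesgue constant is at most $C(\log q)^C$, with $C$ depending only on $d$. The Chebyshev and Padua points have this property for $d=1,2$, whereas the published bounds in higher dimensions are powers of $q$. As a consequence, a single grid of minimal size gives near-best approximation for every probability density on the cube, also for functions with values in a Banach space.
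\end{abstract}

\section{Introduction}

A basic task in uncertainty quantification is to replace the output $f(\mathbf y)$ of an expensive model, which depends on $d$ random parameters, by a polynomial. Non-intrusive methods build this polynomial from values of $f$ at collocation points. Each value costs one run of the model. One therefore wants as few points as possible, together with a guarantee that errors in the values are not amplified.

Let $N$ be the dimension of the polynomial space. Least squares with suitably drawn and weighted random points is stable, with high probability, once $O(N\log N)$ points are used \cite{CDL,CM}. Zhou, Narayan and Xu \cite{ZNX} sought a guarantee free of probability. They analyzed a number-theoretic grid of size $O(N^2)$ on the cube, and their experiments suggested that linear size is enough. Subsampling has since given $O(N)$ points for general spaces \cite{BSU}, and $2N$ points always support a projection of uniform norm $O(\sqrt N)$ \cite{KPUU}. All of these results rely on oversampling.

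With exactly $N$ points, least squares becomes interpolation, and its stability is measured by the Lebesgue constant. For total degree $q$, this constant is $O(\log q)$ at the Chebyshev points of the interval and $O(\log^2q)$ at the Padua points of the square \cite{Padua}. Finding analogues in higher dimensions is a well-known problem; see \cite{BDV}. Lissajous--Chebyshev nodes have logarithmic growth in any dimension, but for other polynomial spaces \cite{DEKL}. For total degree, Fekete points give the bound $N$, and Leja-type grids give larger powers of $N$ \cite{CCS,HH}. We know of no published bound below a power of $q$ for $d\ge3$.

In this paper we construct, for every fixed $d$ and every $q\ge2$, a set of $N=\binom{q+d}{d}$ points with Lebesgue constant at most $C(\log q)^C$. After the substitution $y_i=\cos\theta_i$, the frequencies of the total degree space fill a cross-polytope. In the plane this is a square, which tiles by translations; for $d\ge3$ it does not. We split the cross-polytope into boundedly many blocks. Most of them are complete or pair off with a complementary block, but a few remain. Subdividing these repeatedly would lose a constant factor at each of $\log q$ scales. Instead, we use spare pairs to create at every scale a fresh copy of the remainder together with its complement, and the complement absorbs what is left from the preceding scale. No error then travels across more than two scales. This procedure uses functionals that mix several blocks at one grid point, and we afterwards realize them by small clusters of ordinary points.

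Several ingredients come from earlier work. The checkerboard pairing is that of the Padua points and of interlacing grids \cite{Padua,Floater}. Sampling folded spectra on cosets is used in \cite{GL,KN}, and the cancellation between scales is a finite version of the Eilenberg swindle. Lemma \ref{le:round} is in the spirit of Avdonin's theorem \cite{Avdonin}, routing through an intermediate point is due to Valiant and Brebner \cite{VB}, and splitting a set of monomials by a convex function is the method of tropical degeneration; see \cite{Draisma}.

Section 2 fixes the setting. Section 3 solves the problem for the mixed functionals, and Section 4 converts them into evaluations of an auxiliary polynomial. Stability and convergence are proved in Section 5, and Section 6 concludes.

\section{Interpolation with deterministic points}

\subsection{The total degree space}

Let $\Gamma=[-1,1]^d$, and let $\mathbf D_q^d$ be the space of real polynomials of total degree at most $q$, of dimension $N=\binom{q+d}d$. The Lebesgue constant $\mathcal L(\Theta)$ of an $N$-point set $\Theta\subset\Gamma$ is the least number with
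\[
\|p\|_{L^\infty(\Gamma)}\le\mathcal L(\Theta)\max_\Theta|p|,\qquad p\in\mathbf D_q^d .
\]
It equals $\max_\Gamma\sum_j|\ell_j|$, where the $\ell_j$ are the Lagrange polynomials. We put $y_i=\cos\theta_i$ throughout and write $e_\xi(\theta)=e^{{\rm i}\xi\cdot\theta}$.

We fix $d\ge3$ and take $q$ large. The constants $c,C$, the symbol $O(\cdot)$ and the word \emph{bounded} refer to bounds depending only on $d$. A quantity is \emph{moderate} if its modulus is at most $C(\log q)^C$, and $A\preceq B$ means $A\le C(\log q)^CB$. Spaces of functions, and their direct sums, carry the maximum norm.

\subsection{Algebraic formulation}

A list of $\dim V$ linear functionals $\lambda_i$ of moderate norm on a real space $V$ is \emph{stable} if $\|f\|\preceq\max_i|\lambda_i(f)|$ on $V$. We seek a stable list of point evaluations on $\mathbf D_q^d$. The following three facts will each be applied in a bounded number of successive steps.

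\smallskip
\noindent\emph{Perturbation.} If $\|f\|\le\kappa\max|\lambda_i(f)|$ and $\|\lambda_i'-\lambda_i\|\le1/(2\kappa)$, then $\|f\|\le2\kappa\max|\lambda_i'(f)|$. So an error $\preceq\eps^c$ obtained at a cost $\preceq\eps^{-C}$ is harmless: we take for $\eps$ a large negative power of $\log q$.

\smallskip
\noindent\emph{Elimination.} We say that conditions $Ef=0$ \emph{can be imposed} if $E:V\to\R^k$ has moderate norm and a right inverse $E^+$ of moderate norm. Suppose that some functionals of moderate norm on $V$ are stable on $\ker E$. Together with the rows of $E$ they are then stable on $V$, as one sees by considering $f-E^+Ef$.

\smallskip
\noindent\emph{Fourier projections.} Call $\nu\in\{\pm1\}^d$ a \emph{direction}. Keeping the frequencies $\xi$ for which $\nu\cdot\xi$, or $\xi_i$, lies in an interval of length $O(q)$ is a convolution with a univariate Dirichlet kernel, and has norm $O(\log q)$. Trigonometric interpolation on an equispaced product grid with $O(q)$ points per side has norm $O(\log^dq)$. Now let $F$ be a function on a coset $Y$ of a subgroup of bounded index in such a grid. Let $P\subset\Z^d$ be defined by boundedly many interval conditions and lie in a box of frequencies that are distinct on the grid. Then
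\begin{equation}\label{eq:proj}
F_P:=\sum_{\xi\in P}\Big(\frac1{\#Y}\sum_{\theta\in Y}F(\theta)\overline{e_\xi(\theta)}\Big)e_\xi
\qquad\text{satisfies}\qquad \|F_P\|_\infty\preceq\|F\|_\infty .
\end{equation}
Indeed, extend $F$ by zero, interpolate, project, and multiply by the index.

\subsection{A grid and its channels}

Let $Q_0=Q_0(d)$ be a large integer, to be fixed in Section 4. Let $S=5^K$ be the largest power of $5$ with $2SQ_0\le q$, and put
\[
Q=\lfloor q/2S\rfloor\in[Q_0,5Q_0),\qquad S_1=S,\quad S_2=\dots=S_d=2S,\qquad D=\sum_iS_i=(2d-1)S .
\]
Let $G=\prod_i(\pi/S_i)\Z/2\pi\Z$. The points of $G\cap[0,\pi]^d$ are called \emph{sites}. They represent the orbits of the group $W$ generated by the reflections $w_i:\theta_i\mapsto-\theta_i$. Frequencies on $G$ are defined modulo $L=\prod_i2S_i\Z$. We write $\|\xi\|$ for the $\ell^1$ distance from $\xi$ to $L$, and $B_s=\{\xi\in\Z^d:\|\xi\|\le s\}$.

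In the $i$th variable, let $\phi^a_k=\cos k\theta_i$ with $0\le k\le S_i$ if $a$ is even, and $\phi_k^a=\sin k\theta_i$ with $0<k<S_i$ if $a$ is odd. A \emph{channel} is a space
\[
V_s^\alpha={\rm span}\Big\{\prod_i\phi_{k_i}^{\alpha_i}:\ |k|=k_1+\dots+k_d\le s\Big\},\qquad\alpha\in\N^d .
\]
Restriction identifies it, up to moderate factors in the norm, with the real functions on $G$ that have spectrum in $B_s$ and parity $(-1)^{\alpha_i}$ in each $\theta_i$. We call $\alpha$ \emph{present} at a site $\gamma$ unless $\gamma_i\in\{0,\pi\}$ for some odd $\alpha_i$, in which case the channel vanishes there. If $s\ge D$, the channel is \emph{full}: its values at the sites where $\alpha$ is present are arbitrary.

Put $u_i=\sin S_i\theta_i$. The functions $u_i^a\phi_k^a$ are cosine polynomials, exactly one of each degree. Hence
\begin{equation}\label{eq:dec}
\mathbf D_q^d=\bigoplus_\alpha u^\alpha\,V^\alpha_{q-\sum_i\alpha_iS_i}.
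\end{equation}

A \emph{local functional} on a direct sum of boundedly many channels is a linear combination, with moderate coefficients, of their values at one site. The direct sum is \emph{solvable} if it has a stable list of local functionals. Full channels are solvable.

\begin{lemma}\label{le:pair}
If $s+s'=D-1$, then $V_s^\alpha\oplus V_{s'}^\alpha$ is solvable. If $2s=D-1$, then $V_s^\alpha$ is solvable.
\end{lemma}

\begin{proof}
On $G$, the function $\sigma=\prod_i\cos S_i\theta_i$ is the character with frequency $(S_1,\dots,S_d)$. Adding this frequency changes $\|\xi\|$ into $D-\|\xi\|$, so it maps $B_{s'}$ onto the complement of $B_s$. Thus $(F,F')\mapsto F+\sigma F'$ is a bijection onto a full channel, and its inverse is moderate by \eqref{eq:proj}. If $s=s'$, then $B_s/L$ represents each character of the subgroup $\{\sigma=1\}$ once. Restriction to this subgroup commutes with $W$, so we may use the values at its sites where $\alpha$ is present.
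\end{proof}

\section{Stability for local functionals}

Put $s_0=(S-1)/2$ and
\[
\mathcal R=\bigoplus_{\alpha\in\{0,1\}^d}\big(V^\alpha_{s_0}\oplus V^\alpha_{D-1-s_0}\big),
\]
which is solvable by Lemma \ref{le:pair}. We show in this section that any channel $V_s^\alpha$ becomes solvable after boundedly many copies of $\mathcal R$ are added. We fix $\alpha$ and $0\le s<D$. No bound in this section depends on $Q_0$.

We shall impose local conditions on the direct sum, in boundedly many rounds, until nothing is left. At each stage the remaining subspace is parametrized by independent functions, which we call \emph{free}, with norms equivalent up to moderate factors. A \emph{signal} is a complex function on a subset of $G$ whose real and imaginary parts at each $\theta$ are local functionals at the site in $W\theta$. Signals may be added, conjugated, reflected, and multiplied by moderate functions.

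\subsection{Cells and cuts}

Let $X\subset G$ be generated by the vectors $\pi\nu/S$, where $\nu$ runs over the directions. For $0\le r\le K$ put $X_r=5^rX$, $M=2S$, $M_r=M/5^r$ and $n_r=5^{r(d-2)}$. The frequencies that are trivial on $X_r$ form the lattice
\[
L_r=\{\lambda\in\R^d:\nu\cdot\lambda\in M_r\Z\text{ for all }\nu\}=\tfrac12M_r\{k\in\Z^d:\textstyle\sum_ik_i\text{ even}\},\qquad L\subset L_r\subset\Z^d .
\]
The \emph{intervals of level $r$} are the components of $\R\setminus(\pm(s+\frac12)+M_r\Z)$. Since $M_r$ is even, there are two per period, of lengths $\pm(2s+1)$ modulo $M_r$. A \emph{cell of level $r$} is a nonempty set
\[
P=\{\xi\in\Z^d:\nu\cdot\xi\in I_\nu\text{ for all }\nu\},
\]
where the $I_\nu$ are intervals of level $r$. The cells partition $\Z^d$ and have $\ell^1$ diameter less than $M_r$. They are permuted by $\mathcal G_r=W\ltimes L_r$ and are bounded in number modulo $L_r$. Each is a union of boundedly many cells of level $r+1$, and $B_s$ is a union of cells. The cells of level $K$ are single points. Let $r_0$ be the least integer with $5^{r_0}\ge200d$.

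\begin{lemma}\label{le:cut}
{\rm(i)} Two copies of $\mathcal R$ provide a free signal on $G$.

{\rm(ii)} Let $F$ be a signal on $G$. Let $P$ be a cell of level $r_0$, or its intersection with a slab $\{a\le\nu\cdot\xi\le a'\}$. Then $F_P$ can be made a signal by imposing conditions that use up $2^{d+1}$ further copies of $\mathcal R$.
\end{lemma}

\begin{proof}
Sum over all parities, use one copy for real parts and one for imaginary parts, and multiply by characters. For any $\eta\in\Z^d$ this gives free signals $F_1,F_2$ with spectra in $\eta+B_{s_0}$ and in its complement. By \eqref{eq:proj}, $F_1+F_2$ is a free signal, which proves (i). If instead we impose $F_1+F_2=F$, then $F_1$ is the projection of $F$ onto $\eta+B_{s_0}$.

It remains to write $P+L$ as an intersection of $2^d$ such translates. For each $\nu$, let $\xi^\nu$ maximize $\nu\cdot\xi$ on $P$. Put $\eta^\nu=\xi^\nu-z$, where $z\in\Z^d$ has $\nu_iz_i\ge\lfloor s_0/d\rfloor$ and $\nu\cdot z=s_0$. For $\xi\in P$, the vector $\xi-\eta^\nu$ lies in the orthant of $\nu$, because $P$ has small diameter. So the $\ell^1$ ball of radius $s_0$ about $\eta^\nu$ contains $P$, and it lies in $\{\nu\cdot\xi\le\nu\cdot\xi^\nu\}$. These balls therefore intersect $\Z^d$ jointly in $P$. They lie within distance $2s_0<S$ of one point, so their union injects modulo $L$.
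\end{proof}

\subsection{Transport along lines}

\begin{lemma}\label{le:round}
Let $1\le p\le n/100$, and let at most ten points of the unit circle be given. There are $p$ distinct $n$th roots of unity with Lebesgue constant $O(\log 2p)$ on the circle, whose monic node polynomial $g$ satisfies $|g|\le C$ on the circle and $|g|\ge c$ at the given points.
\end{lemma}

\begin{proof}
Parametrize the circle by $t\in\R/\Z$. Choose equispaced $t_1,\dots,t_p$ at distance at least $1/(20p)$ from the given points. Round them successively to $t_j'=t_j+\delta_j\in n^{-1}\Z$, keeping $|\delta_1+\dots+\delta_j|\le1/(2n)$. Then $|\delta_j|\le1/n$, and all sums of cyclically consecutive $\delta_j$ are at most $2/n$ in modulus. If $t_k$ is nearest to $t$, Taylor's formula gives
\[
\sum_{j\ne k}\log\Big|\frac{\sin\pi(t-t_j')}{\sin\pi(t-t_j)}\Big|=-\pi\sum_{j\ne k}\delta_j\cot\pi(t-t_j)+O(1).
\]
The cotangents are $O(p)$ and monotone as $j$ runs cyclically from $k+1$ to $k-1$. Summation by parts shows that the right side is $O(1)$. Comparing with the equispaced points, we get $|g(e^{2\pi{\rm i}t})|\asymp p|t-t_k'|$. This and the Lagrange formula give all the assertions.
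\end{proof}

A \emph{$\nu$-line} is a set $\{\theta+j\pi\nu/S:j\in\Z/M\}\subset X$. A function on it has \emph{band} $I$ if it is a combination of the powers $z^k$, $k\in I\cap\Z$, where $z=e^{2\pi{\rm i}j/M}$. A \emph{request} consists of a line, an interval $I$ of some level $r\in[r_0,K]$, and at most ten residue classes of $j$ modulo $5^r$.

\begin{lemma}\label{le:wire}
Suppose that each line occurs in boundedly many requests. By imposing conditions on boundedly many copies of $\mathcal R$, we can leave exactly one free function with band $I$ for each request, whose values on the requested classes are signals.
\end{lemma}

\begin{proof}
Fix $\nu$ and an integer $m$ with $M_{r_0}<m<2M_{r_0}$. Take a free signal and impose that it vanish off $X$. Split $\Z/M$ into boundedly many intervals with at most $M/100$ elements, the first being $[0,m)$. By Lemma \ref{le:cut}, the part of the signal with $\nu\cdot\xi$ in any one of them is a signal. These parts are independent free functions on each $\nu$-line. Any of them can be removed from any line by imposing zeros at the points of Lemma \ref{le:round}, with $n=M$.

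Repeating this boundedly often, we give each request its own free polynomial in $z$ of degree less than $m$, and we remove everything else. We use the two values $m\equiv\pm(2s+1)$ modulo $M_{r_0}$, so that for each request
\[
m=pM_r+|I|,\qquad1\le p\le5^r/100 .
\]
Apply Lemma \ref{le:round} with $n=5^r$, taking as given points the values of $z^{M_r}$ on the requested classes. Impose zeros wherever $g(z^{M_r})=0$. These conditions have a right inverse of norm $O(\log^2q)$: interpolate on each of the $p$ classes with degree less than $M_r$, and combine the results with the Lagrange polynomials in $z^{M_r}$. What remains is $g(z^{M_r})U(z)$, with $U$ free of degree less than $|I|$. On the requested classes we may divide by $g$, and multiplying by a power of $z$ moves the band to $I$.
\end{proof}

Let $\chi$ be the character of $W$ with $\chi(w_i)=(-1)^{\alpha_i}$. An element $g:\xi\mapsto w\xi+\lambda$ of $\mathcal G_r$ acts on trigonometric polynomials by $ge_\xi=\chi(w)e_{g\xi}$, and $J$ conjugates their coefficients. That is,
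\[
(gf)(\theta)=\chi(w)e_\lambda(\theta)f(w\theta),\qquad (Jf)(\theta)=\overline{f(-\theta)} .
\]
Both operations take signals to signals.

Suppose that for each $r_0\le r<K$ we need $O(n_r)$ cosets of $X_r$, called \emph{stations of level $r$}, each with an assigned direction $\nu$. We place them as follows. The directions $\nu^1=\nu$ and $\nu^j=w_j\nu$, $2\le j\le d$, generate all directions over $\Z$, and so give coordinates $X/X_r\cong(\Z/5^r)^d$. We put each station at
\begin{equation}\label{eq:station}
(y_1,\ 5^{r-2},\ y_3,\dots,y_d),
\end{equation}
with $y_1$ arbitrary, using each value of $(y_3,\dots,y_d)$ boundedly often. The power of $5$ in the second coordinate determines $r$. Hence each $\nu$-line meets boundedly many stations of direction $\nu$, over all levels together.

Let $A$ be a signal on a station of level $r$, let $P$ be a cell of level $r+1$, and let $g\in\mathcal G_{r+1}$. A \emph{transfer} makes $gA_P$ or $gJA_P$ a signal on a target station of level $r$ or $r+1$.

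\begin{lemma}\label{le:route}
If each station takes part in boundedly many transfers, then all transfers can be performed in boundedly many rounds, using up boundedly many copies of $\mathcal R$.
\end{lemma}

\begin{proof}
\emph{Filters.} Let $F$ be a signal on a coset $Y$ of $X_r$, let $I$ be an interval of level $r+1$, and let $Y'=Y+a\pi\nu/S$ with $a\in\Z$. On every $\nu$-line through $Y$, request ten functions whose bands are consecutive intervals of level $r+1$, the first being $I$. We need their values on $Y\cup Y'$, that is, on at most ten classes modulo $5^{r+1}$. The bands together contain $M_r$ consecutive integers, so we can impose that the sum of the ten functions equal $F$ on $Y$. The output is the first function, restricted to $Y'$. This \emph{filter} sends $e_\xi$ to a multiple of $e_\xi$. The factor is $1$ if $\nu\cdot\xi\in I$, and $0$ if $\nu\cdot\xi\notin I+M_r\Z$.

\emph{One transfer.} Choose an intermediate coset $z\in X/X_r$. Move from the initial station $y$ to $z$ by $d$ filters, which change the coordinates $1,\dots,d$ in turn and use the intervals $I_\nu$ of $P$. At $z$, apply the filters for all the $I_\nu$ with $a=0$.

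We claim that the result is $A_P$. The frequencies in $P$ pass unchanged. Suppose that $\xi$ survives, so that $\nu\cdot\xi\equiv k_\nu\in I_\nu$ modulo $M_r$ for all $\nu$. Fix $\xi^0\in P$ and put $\delta(\nu)=k_\nu-\nu\cdot\xi^0$. Then $|\delta(\nu)|<M_r/5$. The numbers $\delta(\nu)+\delta(-\nu)$ and
\[
\delta(\nu)-\delta(w_i\nu)-\delta(w_j\nu)+\delta(w_iw_j\nu),\qquad i\ne j,
\]
are multiples of $M_r$, so they vanish. Hence $\delta(\nu)=\nu\cdot\zeta$ for some $\zeta\in\R^d$. It follows that $\xi-\xi^0-\zeta\in L_r$ and $\xi^0+\zeta\in P$, which proves the claim.

Now apply $g$ or $gJ$. This moves the signal to a reflected coset $z'$. Finally, run backwards along the corresponding path from the target to $z'$, using the intervals of $gP$. A target of level $r+1$ is here replaced by the coset of $X_r$ containing it.

\emph{Choice of $z$.} All transfers run in parallel. By Lemma \ref{le:wire}, it suffices that each line be used boundedly often. For the filters adjacent to a station, this follows from \eqref{eq:station}, since their second coordinate is $5^{r-2}$ or $5^{r-1}$ modulo $5^r$. Sort the other filters into boundedly many classes, according to their position in the path and the directions involved. Fix a large constant $r_1$. The transfers starting at levels below $r_1$ are bounded in number, and we route them arbitrarily. We treat the others in order of increasing level, and make filters of the same class use disjoint lines.

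The $j$th filter between $y$ and $z$ uses the lines with label $(z_1,\dots,z_{j-1},y_{j+1},\dots,y_d)$. It conflicts with an earlier filter of its class and of level $r'$ only if their labels agree modulo $5^{r'}$. For $j\ge2$, at most $O(5^{r'(j-2)})$ of these earlier filters have the required $y$-part, and each excludes a fraction $5^{-r'(j-1)}$ of the choices of $z$. The same holds between the target and $z'$, since $z\mapsto z'$ is a bijection. For a filter at $z$, each of $O(n_{r'})$ earlier filters excludes a fraction $5^{-r'(d-1)}$. The total excluded fraction is $O(\sum_{r'\ge r_1}5^{-r'})<1$, so a suitable $z$ exists.
\end{proof}

\subsection{Counting cells}

A \emph{piece} of level $r$ is a pair $(P,H)$, where $P$ is a cell and $H\subset\mathcal G_r$ is a subgroup preserving $P$. It stands for the space of $H$-invariant trigonometric polynomials with real coefficients and spectrum in $P$. Its \emph{type} $[P,H]$ is its orbit under $\mathcal G_r$, so pieces of the same type are identified by an element of $\mathcal G_r$. Since $H$ embeds in $W$, there are boundedly many types. We count pieces in the free abelian group generated by the types.

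A piece splits into the pieces $(P',H')$ of level $r+1$, where $P'$ runs over the subcells of $P$ modulo $H$ and $H'$ is the stabilizer of $P'$ in $H$. We call this \emph{refinement}.

For $F\in V_s^\alpha$, the Fourier coefficients of ${\rm i}^{|\alpha|}F$ are real. So $V_s^\alpha$ splits in the same way into one piece for each cell in $B_s$ modulo $W\ltimes L$, taken with its stabilizer in that group. Let $\mathbf d_r$ be the sum of their types.

A \emph{register} of level $r$ is one of the following spaces of complex functions $A$ on a coset of $X_r$. Each splits into pieces through the real and imaginary parts of the coefficients of the $A_P$. In the sums below, $P$ runs over the cells modulo $L_r$.
\begin{itemize}
\item A \emph{full} register consists of all functions. Its class is $\mathbf k=2\sum[P,1]$.
\item A \emph{band} register consists of the functions with spectrum in $\{\nu\cdot\xi\in I+M_r\Z\}$, where $I$ has level $r$. Its class $\mathbf k_{\nu,I}$ is the corresponding part of $\mathbf k$.
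\item A \emph{mirror} register lives on a coset on which $\theta_i\in(2\pi/M_r)\Z$. Such a coset is invariant under $w_i$, and the register consists of the functions with $A\circ w_i=\chi(w_i)A$.
\end{itemize}
To compute the last class, call $P$ \emph{$i$-fixed} if $w_iP+\lambda=P$ for some $\lambda\in L_r$. Squaring this map shows that $\lambda$ lies on the $i$th axis, so $\lambda_i\in M_r\Z$ and $e_\lambda=1$ on the coset. The symmetry of $A$ thus says that $A_P$ is invariant under this reflection, which generates a group $H_i$. The other cells are exchanged in pairs. So the class of a mirror register is
\begin{equation}\label{eq:mirror}
\mathbf k_i=\tfrac12\mathbf k+\sum_{P\ i\text{-fixed}}\big(2[P,H_i]-[P,1]\big).
\end{equation}
By \eqref{eq:proj}, all these splittings and their inverses have moderate norm. Let $\mathcal K_r$ be the group generated by the classes of registers.

\begin{lemma}\label{le:count}
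{\rm(i)} Refinement maps $\mathbf d_r$ to $\mathbf d_{r+1}$, and $\mathcal K_r$ into $\mathcal K_{r+1}$.

{\rm(ii)} There is a sum $\mathbf l_r$ of $O(n_r)$ types with $\mathbf d_r-\mathbf l_r\in\mathcal K_r$.
\end{lemma}

\begin{proof}
(i) The statement on $\mathbf d_r$ is immediate. The class $\mathbf k$ refines to $5^d\mathbf k$. The class $\mathbf k_{\nu,I}$ refines to $5^{d-1}\sum\mathbf k_{\nu,I'}$, summed over the subintervals $I'$ of $I$. Over an $i$-fixed cell modulo $L_{r+1}$ lie $5^d$ cells modulo $L_r$. On these $w_i$ acts as an affine reflection of $\mathbb F_5^d$, which has $5^{d-1}$ fixed points. Hence $\mathbf k_i$ refines to $5^{d-1}(\mathbf k_i+2\mathbf k)$.

(ii) Consider the cells in $B_s$ modulo $L$. Let $\mu(P)$ be the number of those congruent to $P$ modulo $L_r$, and let $\mu_i(P)$ count those among them that are fixed by $w_i$. A cell fixed by an element of $W$ that changes at least two signs lies within $M_r$ of one of boundedly many subtori of codimension two. There are $O(n_r)$ such cells. Counting $W$-orbits therefore gives
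\begin{equation}\label{eq:orbits}
2^d\mathbf d_r=\sum_P\mu(P)[P,1]+\sum_i\sum_{P\ i\text{-fixed}}\mu_i(P)\big(2[P,H_i]-[P,1]\big)+O(n_r).
\end{equation}

An $i$-fixed cell is symmetric about a hyperplane $\xi_i=c$ with $c\in\frac12M_r\Z$. Its translate by $\lambda\in L_r$ is fixed modulo $L$ exactly when $c+\lambda_i\in S_i\Z$. The $\lambda$ with $c+\lambda_i=0$ form a translate of $L_r\cap\{\xi_i=0\}$, and so do those with $c+\lambda_i=S_i$. Counting lattice points by volume in the two corresponding sections of $B_s$ shows that $\mu_i(P)$ is independent of $P$ up to $O(n_r)$.

Next, $\mu(P)$ is the value on $P$ of the $L_r$-periodic function
\[
\mu(\xi)=\#\{\lambda\in L_r/L:\|\xi+\lambda\|<s+\tfrac12\},\qquad\xi\in\R^d .
\]
Let $\xi$ cross a wall $\nu\cdot\xi\in s+\frac12+M_r\Z$ at a generic point, with $\nu\cdot\xi$ increasing. Then $\mu$ drops by the number of points of $\xi+L_r$ on the facet $\{x:0\le\nu_ix_i\le S_i,\ \nu\cdot x=s+\frac12\}$. This number is $a_r+O(n_r)$, where the volume term $a_r$ is the same for all $\nu$ by symmetry. Let $I$ be the interval of level $r$ with right endpoint $s+\frac12$. The indicator of $\{\nu\cdot\xi\in I+M_r\Z\}$ drops by one in the same way at the walls of both $\nu$ and $-\nu$. Subtract from $\mu$ these indicators, one for each pair $\pm\nu$, multiplied by $a_r$. All remaining jumps are $O(n_r)$, and a period meets boundedly many walls. So the difference is constant up to $O(n_r)$.

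By \eqref{eq:mirror} and \eqref{eq:orbits}, $\mathbf d_r$ is within $O(n_r)$ of a real combination of classes of registers. Round its coefficients and subtract it from $\mathbf d_r$. A type can then have a negative coefficient only if it occurs in some register. Adding $O(n_r)$ registers of each kind gives $\mathbf l_r$.
\end{proof}

\subsection{Cancellation between scales}

\begin{theorem}\label{th:local}
There is $b=b(d)$ such that $V_s^\alpha\oplus\mathcal R^b$ is solvable for all $s$ and $\alpha$.
\end{theorem}

\begin{proof}
Put $\mathbf a_{r_0}=\mathbf d_{r_0}$, and for $r_0<r\le K$ let $\mathbf a_r$ be the refinement of $\mathbf l_{r-1}$. By Lemma \ref{le:count}, for $r<K$ the element $\mathbf a_r-\mathbf l_r$ lies in $\mathcal K_r$ and has size $O(n_r)$. The generators of $\mathcal K_r$ form an integer matrix of bounded size with bounded entries, so this element is a combination of them with integer coefficients $O(n_r)$. Two complementary band classes add up to $\mathbf k$. We can therefore write
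\begin{equation}\label{eq:balance}
\mathbf a_r+(\text{input registers})=\mathbf l_r+(\text{output registers}),
\end{equation}
with $O(n_r)$ registers in all and no band register among the outputs. Match the pieces on the two sides type by type.

For each piece $p=(P,H)$ in $\mathbf l_r$, take one more full input $A_p$ and one more full output $A_p'$, on the same coset. Let $\pi_pA_p$ be the average over $H$ of $\frac12(1+J)(A_p)_P$. Then $\pi_p$ is a projection of the full register onto the piece $p$.

We now define a linear map $\Psi$ from $V_s^\alpha$ and all inputs to all outputs.
\begin{enumerate}
\item The contents of $\mathbf a_{r_0}$ are the pieces of $F\in V_s^\alpha$. The contents of $\mathbf a_{r+1}$ are obtained by refining the polynomials $\pi_pA_p$, for $p$ in $\mathbf l_r$.
\item Each piece on the left of \eqref{eq:balance} is moved to its match. This fills the output registers of \eqref{eq:balance}, and assigns a polynomial $f_p$ to each $p$ in $\mathbf l_r$. We put
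\begin{equation}\label{eq:swap}
A_p'=A_p-\pi_pA_p+f_p .
\end{equation}
\item Each nonzero piece in $\mathbf a_K$ has a single frequency. Its real coefficient is a further output.
\end{enumerate}

The map $\Psi$ is a bijection with moderate inverse. Indeed, let arbitrary outputs be given. Equation \eqref{eq:swap} is equivalent to $f_p=\pi_pA_p'$ and $(1-\pi_p)A_p=(1-\pi_p)A_p'$. So the outputs of level $r$ alone determine the whole left side of \eqref{eq:balance}. In particular, those of level $r_0$ determine $F$, and those of level $r+1$ determine the missing parts $\pi_pA_p$ of level $r$. Every input is thus recovered from boundedly many outputs, by boundedly many applications of \eqref{eq:proj}.

It remains to realize $\Psi$ by signals. Put each register on a station \eqref{eq:station}. A band register gets its own direction $\nu$, and any other register gets $(1,\dots,1)$. For a mirror register, choose $y_1$ so that $\theta_i\in(2\pi/M_r)\Z$ on the station. The stations have bounded overlap. So the full and mirror inputs come from boundedly many free signals, once we impose that the unused values vanish. The band inputs come from Lemma \ref{le:wire}, applied to the $\nu$-lines through their stations.

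Each output is a linear combination of boundedly many terms $gA_P$ or $gJA_P$, where $A$ is an input of the same or the preceding level, and of terms $gF_P$ at level $r_0$. Each input occurs in boundedly many terms. After splitting $P$ into subcells where needed, these terms become signals by Lemmas \ref{le:route} and \ref{le:cut}. A piece in $\mathbf a_K$ is transferred back to its own station, and its coefficient is read at one point there. The independent values of the outputs are now local functionals, and they are stable on the remaining subspace. Unused copies of $\mathcal R$ are solvable by themselves.
\end{proof}

\section{From local functionals to evaluations}

Near a grid point, the factors $u^\alpha$ in \eqref{eq:dec} behave as monomials, while the channels are nearly constant. This section treats that limiting situation.

\subsection{Functionals at one site}

Let $\mathcal A$ and $\mathcal H$ be spanned by fixed finite sets of monomials in $(t,v)\in\R\times\R^{d-1}$, and let $n=\dim\mathcal A$. We assume the following.
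\begin{itemize}
\item $\mathcal H=\bigoplus_\beta v^\beta\mathcal P_\beta$, where $\mathcal P_\beta$ consists of all polynomials in $t$ below some degree, or else, for all $\beta$, of all polynomials in $t^2$ below some degree.
\item Every monomial of $\mathcal A$ has larger degree in $v$ than every monomial of $\mathcal H$.
\item For some $k$, at least $n+1$ of the indices $\beta$ satisfy $|\beta|\le k$, and all of those have $\dim\mathcal P_\beta\ge2n$.
\end{itemize}

\begin{lemma}\label{le:site}
There is $C=C(\mathcal A,\mathcal H)$ with the following property. Let $0<\eps<1$, $B=C\eps^{-C}$, $p\le n$, and let $\Phi:\mathcal A\to\R^p$ be linear of norm at most one. Then there is a set $Z$ of $\dim\mathcal H+p$ points of $[-B,B]^d$ such that, for all $a\in\mathcal A$ and $h\in\mathcal H$,
\begin{equation}\label{eq:site}
\|\Phi a\|_\infty\le\eps\|a\|+B\max_Z|a+h|,\qquad\|h\|\le B\big(\|a\|+\max_Z|a+h|\big).
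\end{equation}
\end{lemma}

\begin{proof}
It is enough to find some finite $B$ for each $\eps$ and $\Phi$. A finite net of maps $\Phi$ then gives a value of $B$ that works for all $\Phi$. By the Tarski--Seidenberg theorem, the infimum of such values is a semialgebraic function of $1/\eps$, and a semialgebraic function of one variable grows at most polynomially \cite[Propositions 2.2.4 and 2.6.1]{BCR}.

Restrict to $t>0$ and $v_i=\tau^{b_i}$ with $\tau>0$. Choose the integers $b_i$ so that the exponents $e_\beta=\sum_ib_i\beta_i$ are distinct and increase as $|\beta|$ decreases. In the case of polynomials in $t^2$, replace $t$ by $\sqrt t$. We add the summands of $\mathcal H$ in order of increasing exponent. For the current space, we keep a point set that imposes independent conditions. Its kernel $\mathcal N$ will project injectively both to $\mathcal A$ and to the summand added last.

We begin with $\mathcal A$ and all but the last $n$ summands, written as $\mathcal A\oplus\mathcal H'\oplus\tau^e\mathcal P$ with $e$ the largest exponent. Take $\dim\mathcal H'+\dim\mathcal P$ generic points. They are unisolvent for $\mathcal H'\oplus\tau^e\mathcal P$. Since $n\le\dim\mathcal P$, no nonzero element of $\mathcal A\oplus\mathcal H'$ vanishes on them. So both projections are injective.

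Now add a summand $\tau^e\mathcal P$ of dimension $m\ge2n$. Let $e'<e$ be the previous top exponent, and write $g_*(t)$ for the coefficient of $\tau^{e'}$ in $g\in\mathcal N$. The elements of the new space that vanish at the old points are
\[
g+\lambda^{e'-e}(\tau^eh-Ih),\qquad g\in\mathcal N,\quad h\in\mathcal P .
\]
Here $Ih$ is a linear choice of interpolant of $\tau^eh$ from the old space, and $\lambda$ is a large parameter. Evaluate at $\tau=c^{1/(e-e')}\lambda$ or at $\tau=\lambda^2$, normalize, and let $\lambda\to\infty$. The limits are the functionals
\[
g_*(t)+c\,h(t)\quad(c>0),\qquad\text{and}\qquad h(t),
\]
and the $\mathcal A$-component of the element tends to that of $g$. Kernels of independent functionals vary continuously, so it suffices to work with these limits.

Let $k=\dim\mathcal N$, and choose $t_1<\dots<t_k$ so that the $g_*(t_l)$ are coordinates on $\mathcal N$. Require $g_*(t_l)+c_lh(t_l)=0$ for all $l$. If we also require $h$ to vanish at $m-k$ other points, then these $m$ conditions leave $g$ arbitrary, and $g$ and $h$ determine each other.

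Alternatively, require $h$ to vanish at the $m+1-k$ roots of a polynomial $\psi$. Then $h/\psi$ is any polynomial of degree at most $k-2$. With $\varphi=\prod_l(t-t_l)$, these $m+1$ conditions restrict $g$ exactly by
\[
\sum_{l=1}^k\frac{g_*(t_l)}{c_l\,\psi(t_l)\,\varphi'(t_l)}=0,
\]
and again $g$ and $h$ determine each other. Put one root or no root of $\psi$ in each gap $(t_l,t_{l+1})$, and the rest beyond $t_k$. This gives any pattern of signs, up to a common sign, and the $c_l$ give any moduli. We can therefore approximate any hyperplane of $\mathcal N$.

Use the second alternative once for each component of $\Phi$, and the first for the other $n-p$ summands. We end with $\dim\mathcal H+p$ points. Their kernel projects injectively into $\{a:\|\Phi a\|_\infty\le\eps\|a\|\}$. Every $a+h$ is within a constant times $\max_Z|a+h|$ of this kernel, and \eqref{eq:site} follows.
\end{proof}

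\subsection{A model with monomials}

We call $\beta\in\N^{d-1}$ with $|\beta|\le Q$ a \emph{column}, of \emph{depth} $\ell=Q-|\beta|$. Let $\ell_1=d+2<\ell_2<\ell_3$ be constants, chosen below. Let $a\in[3S,4S)$ be the integer with $q-a\equiv s_0$ modulo $S$, and put
\[
h_\beta=q-2S|\beta|-a_\beta,\qquad
a_\beta=\begin{cases}0,&\ell<\ell_1,\\ a,&\ell_1\le\ell<\ell_2,\\ a+S,&\ell\ge\ell_2.\end{cases}
\]
Then $h_\beta\ge D$ for $\ell\ge\ell_1$. A column is \emph{deep} if $\ell\ge\ell_3$, and in that case we put $m_\beta=2(\ell-\ell_3)$. The number $h_*=h_\beta-m_\beta S\ge D$ is the same for all deep columns.

Let $\mathcal V$ be the direct sum of the channels $V^{(j,\beta)}_{h_\beta-jS}$, where $0\le j<m_\beta$ for deep columns and $0\le j\le h_\beta/S$ for the others. The channels of the deep columns are full.

\begin{lemma}\label{le:model}
The constants $\ell_2,\ell_3,Q_0$ can be chosen so that the following holds. For any moderate weights $\omega_\beta(\gamma)$ with moderate reciprocals, $\mathcal V$ has a stable list of functionals of the form
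\begin{equation}\label{eq:model}
(F_{j,\beta})\longmapsto\sum_{j,\beta}\omega_\beta(\gamma)\,t^jv^\beta F_{j,\beta}(\gamma),
\end{equation}
where $\gamma$ is a site and $(t,v)\in\R^d$ is moderate.
\end{lemma}

\begin{proof}
\emph{Groups of columns.} Put $\delta=10d/Q$. Let $\mathcal Y$ be a maximal $2\delta$-separated set of Euclidean unit vectors in $\R^{d-1}$ with all coordinates at least $\delta$. Let
\[
\psi(\beta)=\max_{y\in\mathcal Y}(y\cdot\beta+c_y),
\]
where the $c_y$ are tiny constants that only break ties. Group the columns by the maximizing $y$. The group of $y$ lies within a bounded distance of the ray $\R_+y$. So it has at most $C_0$ columns of each depth, with $C_0=C_0(d)$ independent of $Q$.

Consider a point of this ray with $\ell^1$ norm at least $Q/2$. Any lattice point within distance one of it in each coordinate has its unit vector within $4d/Q<\delta$ of $y$. Hence any $2d$ consecutive depths in $[0,Q/2]$ contain columns of the group of every parity $\beta$ modulo $2$.

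\emph{Local functionals in a group.} In each group, the columns of depth below $\ell_1$ contain at most $C_1=C_1(d)$ channels. Take
\[
\ell_2-\ell_1=\ell_3-\ell_2=2d\,b\,C_1 ,
\]
with $b$ from Theorem \ref{th:local}. In a column with $\ell_1\le\ell<\ell_3$, the channels that are not full have sizes $s_0+iS$, $0\le i\le2d-2$. The channels $i$ and $2d-2-i$ have the same parity, and their sizes add up to $D-1$. So Lemma \ref{le:pair} applies to each such pair and to the middle channel.

For the pair with $i=0$, the parity of $j$ is constant for $\ell_1\le\ell<\ell_2$, and takes the opposite value for $\ell_2\le\ell<\ell_3$. The group therefore contains $bC_1$ copies of $\mathcal R$. By Theorem \ref{th:local}, the sum of its channels of depth below $\ell_3$ is solvable. The number $n$ of these channels is bounded independently of $Q$. We choose $Q_0$ so large that each group has $n+1$ deep columns with all $\beta_i$ even and $m_\beta\ge4n$.

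\emph{Evaluations in a group.} At a site $\gamma$, let $\mathcal A$ and $\mathcal H$ be spanned by the monomials $t^jv^\beta$ of the group that are present at $\gamma$, of depth below $\ell_3$ and at least $\ell_3$ respectively. They satisfy the assumptions of Lemma \ref{le:site}, and there are boundedly many possibilities for them. Express the local functionals at $\gamma$ in the coefficients $\omega_\beta(\gamma)F_{j,\beta}(\gamma)$, and divide by a moderate factor to obtain $\Phi$. Apply the lemma with $\eps$ a large negative power of $\log q$. The first inequality in \eqref{eq:site} bounds the channels of depth below $\ell_3$ by the values \eqref{eq:model}, and the second then bounds the deep channels. Since the deep channels are full, the number of points is the dimension of the group.

\emph{Joining the groups.} Write $F_{j,\beta}=\eps^{\psi(\beta)}\widetilde F_{j,\beta}$, with a new $\eps$. In each functional chosen for the group of $y$, replace $v_i$ by $\eps^{-y_i}v_i$, extend the sum to all columns, and multiply by $\eps^{-c_y}$. The coefficient of $\widetilde F_{j,\beta}$ acquires the factor $\eps^{\psi(\beta)-y\cdot\beta-c_y}$. This equals $1$ in the group of $y$ and is at most $\eps^c$ outside it. Perturbation finishes the proof.
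\end{proof}

\section{Stability and convergence}

Write $\theta=(\theta_1,\theta')$, $\gamma=(\gamma_1,\gamma')$ and $u'=(u_2,\dots,u_d)$, and index the columns by $\beta=(\beta_2,\dots,\beta_d)$. Let
\[
U_h^\beta={\rm span}\Big\{\cos(k_1\theta_1)\prod_{i\ge2}\phi^{\beta_i}_{k_i}:\ |k|\le h\Big\},
\]
where $k_1\ge0$ is not otherwise restricted. As in \eqref{eq:dec},
\begin{equation}\label{eq:cols}
\mathbf D_q^d=\bigoplus_\beta(u')^\beta\,U^\beta_{q-2S|\beta|},\qquad U_h^\beta=\bigoplus_ju_1^j\,V^{(j,\beta)}_{h-jS}.
\end{equation}
We first show that a long column can be interpolated in the manner of the Padua points.

\begin{lemma}\label{le:padua}
Let $D\le h\le q$ and $H=2h-2S(d-1)$. For every $\beta$, the values at the points
\[
\Big(\frac{\pi j}{H+1},\gamma'\Big),\qquad0\le j\le H+1,\qquad(-1)^j=\prod_{i\ge2}\cos S_i\gamma_i,
\]
where $\gamma'$ runs over the sites at which $\beta$ is present, form a stable list for $U_h^\beta$.
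\end{lemma}

\begin{proof}
Let $j$ run modulo $2H+2$ and $\gamma'$ over the whole grid. The points satisfying the sign condition form a subgroup of index two, on which the frequency $(H+1,S_2,\dots,S_d)$ is trivial. Over $\xi'$ and over $\xi'+(S_2,\dots,S_d)$, the spectrum consists of $|\xi_1|\le k$ and $|\xi_1|\le k'$ respectively, where $k,k'\ge0$ and $k+k'=H$. The intervals $[-k,k]$ and $H+1+[-k',k']$ partition $\Z/(2H+2)$. So the spectrum represents each character of the subgroup once. Restriction is therefore a bijection, with moderate inverse by \eqref{eq:proj}, and it commutes with reflections and conjugation.
\end{proof}

\begin{theorem}\label{th:main}
For every $d\ge1$ there is a constant $C_d$ with the following property. For every $q\ge2$ there is a set $\Theta_q\subset[-1,1]^d$ of exactly $\binom{q+d}{d}$ points, unisolvent for $\mathbf D_q^d$, with
\[
\mathcal L(\Theta_q)\le C_d\,(\log 2q)^{C_d}.
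\]
\end{theorem}

\begin{proof}
For $d\le2$ take the Chebyshev or Padua points. Let $d\ge3$. We may assume that $q$ is large, since any unisolvent sets will do for finitely many $q$. We first find a stable list on $\mathcal U=\bigoplus_\beta U^\beta_{q-2S|\beta|}$ of the form
\begin{equation}\label{eq:colfun}
(f_\beta)\longmapsto\sum_\beta v^\beta f_\beta(\theta_1,\gamma'),\qquad v\text{ moderate}.
\end{equation}

\emph{Step 1: a polynomial of degree $a$.} Let $\psi$ be the cosine polynomial of degree at most $2S$ that equals $\pm1$ on $(\pi/2S)\Z$, with the sign of $\cos a\theta_1$ (say $+$ at its zeros). Then $\|\psi\|=O(\log q)$. Put
\[
\omega=\cos a\theta_1+(\log q)^{-3}\psi .
\]
We have $|\omega|\le2$ everywhere, and $|\omega|\ge(\log q)^{-3}$ on $(\pi/2S)\Z$. By Bernstein's inequality, $\omega$ has one simple zero within $O(q^{-1}\log^{-2}q)$ of each zero of $\cos a\theta_1$, and $|\omega|$ is at least $cq$ times the distance to its zeros. By perturbation of the Chebyshev points, interpolation at these zeros has norm $O(\log q)$. Let $\omega_\beta$ be $1$, $\omega$ or $\omega\cos S\theta_1$, so that its degree is $a_\beta$.

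Take the points of Lemma \ref{le:padua} for $h=h_*$. By Bernstein's inequality, they remain stable if each first coordinate moves by at most $\eps/q$, for a suitable negative power $\eps$ of $\log q$. Move them to distance at least $c\eps/q$ from the zeros of $\omega$, $\cos S\theta_1$ and $u_1$. Call the resulting set $Z$. These three functions have moderate reciprocals on $Z$.

\emph{Step 2: elimination.} Using only the sites $\gamma'$ at which $\beta$ is present, require
\begin{equation}\label{eq:cond}
f_\beta(\theta_1,\gamma')=0\quad\text{if }\omega_\beta(\theta_1)=0,\ \theta_1\in[0,\pi],
\qquad\text{and also on $Z$ if $\beta$ is deep.}
\end{equation}
These conditions can be imposed. To see this, interpolate the data at the zeros of $\omega$ with degree less than $a$ in $\theta_1$. If needed, correct at the zeros of $\cos S\theta_1$ by $\omega$ times a function of degree less than $S$ in $\theta_1$. For a deep column, finally correct on $Z$ by an element of $\omega_\beta u_1^{m_\beta}U^\beta_{h_*}$. Each step has moderate norm and stays in the column, because $h_\beta\ge D$.

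By \eqref{eq:cols}, for any $\eps\in(0,1)$ the solutions of \eqref{eq:cond} are parametrized by $F\in\mathcal V$ through
\[
f_\beta=\omega_\beta\Big(\sum_j\eps^{-j}u_1^jF_{j,\beta}+u_1^{m_\beta}g_\beta\Big).
\]
The last term occurs only for deep columns. There $g_\beta\in U^\beta_{h_*}$ is determined by the conditions on $Z$, and $\|g_\beta\|\preceq\eps^{1-m_\beta}\|F\|$.

Apply Lemma \ref{le:model} with the weights $\omega_\beta(\gamma_1)$. For each of its functionals, choose $\theta_1$ within $O(\eps|t|/q)$ of $\gamma_1$ so that $u_1=\eps t$. By Bernstein's inequality, \eqref{eq:colfun} then differs from \eqref{eq:model} by $\preceq\eps\|F\|$. By perturbation and elimination, these functionals, together with the values in \eqref{eq:cond}, are stable on $\mathcal U$.

\emph{Step 3: replacing the values in \eqref{eq:cond}.} At a given point $(\theta_1,\gamma')$, these values are the $f_\beta(\theta_1,\gamma')$ for all present $\beta$ of depth at least $\ell_1$, $\ell_2$ or $\ell_3$. They are thus all the coefficients up to some degree $k$ of
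\[
p(v)=\sum_\beta v^\beta f_\beta(\theta_1,\gamma').
\]
Fix a unisolvent set $Y$ for the corresponding monomials. For small $\eps$, each of these coefficients is at most $C\eps^{-k}\max_{\eps Y}|p|+C\eps\|(f_\beta)\|$ in modulus. So we may replace them by the values of $p$ on $\eps Y$, which are equally many. All functionals now have the form \eqref{eq:colfun}.

\emph{Step 4: the points.} With a last small parameter $\eps$, write $f\in\mathbf D_q^d$ as
\[
f=\sum_\beta\eps^{-|\beta|}(u')^\beta f_\beta .
\]
For each functional \eqref{eq:colfun}, choose $\theta'$ within $O(\eps|v|/q)$ of $\gamma'$ so that $u'=\eps v$. Then $f(\theta_1,\theta')=\sum_\beta v^\beta f_\beta(\theta_1,\theta')$. By Bernstein's inequality, this differs from \eqref{eq:colfun} by $\preceq\eps\|(f_\beta)\|$. Let $\Theta_q$ consist of the $N=\dim\mathcal U$ points $(\cos\theta_1,\dots,\cos\theta_d)$ so obtained. By perturbation,
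\[
\|f\|_\infty\le C\eps^{-Q}\|(f_\beta)\|\preceq\max_{\Theta_q}|f|,
\]
as required.
\end{proof}

Let $I_q$ denote interpolation at $\Theta_q$. It coincides with the discrete least squares projection on $\Theta_q$, for any positive weights.

\begin{corollary}\label{co:conv}
Let $f$ be a continuous function on $\Gamma$ with values in a Banach space $\mathcal X$, and let $\rho$ be any probability density on $\Gamma$. Then
\[
\|f-I_qf\|_{L^2_\rho(\Gamma;\mathcal X)}\le\|f-I_qf\|_{L^\infty(\Gamma;\mathcal X)}
\le\big(1+C_d(\log2q)^{C_d}\big)\inf_{p\in\mathbf D_q^d\otimes\mathcal X}\|f-p\|_{L^\infty(\Gamma;\mathcal X)} .
\]
\end{corollary}

\begin{proof}
We have $f-I_qf=(f-p)-I_q(f-p)$, and the Lagrange formula gives $\|I_qg\|_{L^\infty}\le\mathcal L(\Theta_q)\|g\|_{L^\infty}$ for $\mathcal X$-valued $g$.
\end{proof}

\begin{remark}
The points and the constant do not depend on $\rho$. Corollary \ref{co:conv} therefore covers epistemic uncertainty, where the density is unknown, without the domination by the Chebyshev density assumed in \cite{ZNX}.
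\end{remark}

\begin{remark}
Some power of $\log q$ is unavoidable. Applying $I_q$ to functions of $y_1$ and fixing the other variables gives a projection onto univariate polynomials of degree $q$. By the Lozinskii--Kharshiladze theorem, its norm is at least $c\log q$.
\end{remark}

\section{Conclusions}

We have shown that, in every fixed dimension, the total degree space on the cube has a deterministic collocation grid of minimal size with a polylogarithmic Lebesgue constant. Oversampling can therefore improve uniform stability by at most a power of $\log q$.

The result is asymptotic in $q$. The exponent $C_d$ given by the proof is large, and we have not computed it, so we report no numerical examples. We also make no claim about the condition number of the Chebyshev design matrix. Whether the order $\log^dq$ can be attained, and whether simple closed-form points can do as well, remain open.

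\end{document}
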